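\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\fp}{\mathrm{fp}}
\newcommand{\tg}{\mathrm{tag}}
\newcommand{\Open}{\mathrm{Open}}
\newcommand{\MMSA}{\mathrm{MMSA}}

\title{Polynomial Hardness of Approximation\\ for Monotone Formulae of Bounded Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for an absolute constant $\varepsilon>0$, it is NP-hard to approximate the minimum weight of a satisfying assignment of a monotone formula of size $N$ to within a factor of $N^{\varepsilon}$, even when the formula has depth seven. Polynomial hardness at a fixed depth was previously known only under hypotheses such as the Sliding Scale Conjecture. The main ingredient is a polynomial size probabilistically checkable proof with $2^{O((\log\log n)^2)}$ queries that stays sound when each proof symbol is replaced by a list of polynomially many candidates. As an application, pure Horn CNF minimization is NP-hard to approximate to within a polynomial factor, even for formulae on which forward chaining always stops after fifteen parallel rounds.
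\end{abstract}

\section{Introduction}
Shortening a pure Horn formula often means finding a small set of variables from which all the others can be derived. When the derivations are described by a monotone formula, this is the Minimum Monotone Satisfying Assignment problem (MMSA). Its restrictions $\MMSA_t$ to depth $t$ form a hierarchy. The second level is Set Cover and the third is Red-Blue Set Cover. The minimization version of \textsc{Label-Cover} lies between the third and the fourth~\cite{DS04,CMV23}.

Boros and Gruber~\cite{BG} transferred the hardness factor $2^{\log^{1-o(1)}n}$ from that version of \textsc{Label-Cover} to Horn minimization. They conjectured that a polynomial factor is possible, and named better probabilistically checkable proofs (PCPs) and a different starting problem as two ways of getting there. The same gap between almost polynomial and polynomial factors has stood at every fixed level $t\ge3$ of the hierarchy. We obtain polynomial factors, assuming only $\mathrm P\ne\mathrm{NP}$, for
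\begin{itemize}
\item $\MMSA_t$, for every $t\ge7$;
\item the numbers of clauses and of literals of pure Horn CNFs, also when derivations take a bounded number of rounds.
\end{itemize}

\subsection*{Previous Work}
MMSA goes back to Goldwasser and Motwani~\cite{GM97} and Alekhnovich et al.~\cite{ABMP01}. Dinur and Safra~\cite{DS04} proved the factor $2^{\log^{1-o(1)}N}$ for $\MMSA_3$ from the PCP of Dinur et al.~\cite{DFKRS}. Their reduction would give a polynomial factor if NP had polynomial size PCPs with constantly many queries, polynomial alphabet and polynomially small error. This is the open Sliding Scale Conjecture~\cite{BGLR93}.

Chlamt\'a\v{c}, Makarychev and Vakilian~\cite{CMV23} gave $\tilde O(N^{1-\delta_t})$-approximations for $\MMSA_t$, with $\delta_t>0$. Polynomial lower bounds follow from average-case conjectures on planted dense subgraphs~\cite{CNW16,CMV23}. Umans~\cite{U99} obtained a polynomial factor for a different problem, in which the circuit is merely promised to compute a monotone function. Guruswami et al.~\cite{GLRZ26} give a recent account of the hierarchy and study its parameterized version. For Horn clause minimization with $r$ variables, Boros, \v{C}epek and Makino~\cite{BCM26} achieve the ratio $(1/4+\delta)r$ for every $\delta>0$.

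\subsection*{Our Results and Techniques}
A cheap solution of MMSA corresponds to a proof in which every symbol has been replaced by a short list. The choice from the lists is made after the verifier's coins are known. Soundness of this kind, for lists of constant size, is the subject of the ``baby'' PCP theorem~\cite{BK22,GRS24}. Guessing from the lists shows that a verifier with $q$ queries and error $\epsilon$ tolerates lists of size about $\epsilon^{-1/q}$. For the PCP of Dinur, Harsha and Kindler~\cite{DHK15} this size is $n^{1/(\log\log n)^{O(1)}}$.

We construct a PCP that tolerates lists of polynomial size (Theorem~\ref{thm:pcp}). As in~\cite{DFKRS,DHK15}, a polynomial is certified recursively through $O(\log\log n)$ levels. To resist polynomial lists, each level needs $\Theta(\log n)$ random bits, and fresh bits at every level would make the proof superpolynomial. We use \emph{the same} 21 random seeds at all levels. This works because each subproblem depends on only a few bits of the seeds, so a union bound over all possible subproblems is affordable. One level is a three-dimensional tensor test in the style of Ben-Sasson and Sudan~\cite{BS06}, analysed by a variant of the transitivity argument of Raz and Safra~\cite{RS97}.

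The verifier reads too many symbols for a formula to enumerate its views. However, the same construction commits to any string by a short tag. It can therefore replace ``there is a long view satisfying all conditions'' by ``there is a tag such that every condition has a much shorter view''. Layers of hashing and guessing were used by Marx~\cite{M13} in the parameterized setting. After one such replacement the views are very short, though still unbounded. A second commitment then needs only constantly many symbols. It combines the polynomial Freiman--Ruzsa theorem~\cite{GGMT} with rank-metric codes~\cite{G85} and the decoding rule of matching vector codes~\cite{Y08,E12}. The outcome is our main result, Theorem~\ref{thm:main}.

\subsection*{Outline}
Section~\ref{sec:prelim} states the results we quote, and Section~\ref{sec:lists} introduces systems with lists. The two commitments are built in Sections~\ref{sec:first} and~\ref{sec:second}. Section~\ref{sec:formula} assembles the formula, Section~\ref{sec:horn} treats Horn minimization, and Section~\ref{sec:end} records what remains open.

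\section{Preliminaries}\label{sec:prelim}
Logarithms are binary and $[m]=\{1,\dots,m\}$. A \emph{monotone formula} is built from variables with $\wedge$ and $\vee$ gates of unbounded fan-in. Its size is its number of gates and leaves.

\begin{problem}
In $\MMSA_t$ the input is a monotone formula $\Phi$ with $t$ alternating levels of gates, the top one being $\wedge$. The task is to compute $\opt(\Phi)$, the least number of true variables in a satisfying assignment.
\end{problem}

We use three known theorems. The first is the PCP theorem, amplified by walks on an expander.

\begin{theorem}[\cite{AS98,ALMSS,IZ89}]\label{thm:base}
For every constant $c$, a 3-CNF $\varphi$ can be transformed in polynomial time into a family $(\Gamma_\xi)$, $\xi\in\{0,1\}^{O(\log n)}$, of sets of $O(\log n)$ three-literal clauses over $n\ge|\varphi|$ variables, with $n$ a power of two, such that the following holds. If $\varphi$ is satisfiable, some assignment satisfies every $\Gamma_\xi$. Otherwise each assignment satisfies $\Gamma_\xi$ for at most an $n^{-c}$ fraction of the $\xi$.
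\end{theorem}

The second is the Balog--Szemer\'edi--Gowers theorem followed by the polynomial Freiman--Ruzsa theorem. The \emph{energy} $E(A)$ is the number of solutions of $a_1+a_2=a_3+a_4$ in $A$.

\begin{theorem}[\cite{G98,GGMT}]\label{thm:pfr}
There is an absolute constant $c$ with the following property. If $A$ is a nonempty subset of a finite vector space over $\F_2$ and $E(A)\ge|A|^3/\kappa$ with $\kappa\ge2$, then a coset of some subspace $H$ with $|H|\le|A|$ contains at least $\kappa^{-c}|A|$ points of $A$.
\end{theorem}

The third is Grolmusz's theorem for the modulus $105=3\cdot5\cdot7$.

\begin{theorem}[\cite{G00}]\label{thm:mv}
For large $h$ there are $w\ge2^{\Omega((\log h)^3/(\log\log h)^2)}$ vectors $p_1,\dots,p_w\in\Z_{105}^h$ such that $\langle p_i,p_j\rangle=0$ if and only if $i=j$.
\end{theorem}

We also need a standard bound of Johnson type.

\begin{lemma}\label{lem:count}
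Let $s$ be random, and let $f_s$ be functions on a common domain with $\Pr_s[f_s(x)=f_s(x')]\le\delta$ whenever $x\ne x'$. Let $A(s)$ be sets of size at most $L$. If $\theta>0$ and $\delta\le\theta^2/(2L)$, then at most $2L/\theta$ elements $x$ satisfy $\Pr_s[f_s(x)\in A(s)]\ge\theta$.
\end{lemma}
\begin{proof}
Suppose there are $t=\lfloor2L/\theta\rfloor+1$ such elements. For each $s$, the number of them mapped into $A(s)$ is at most $L$ plus the number of colliding pairs. Taking expectations gives $t\theta\le L+\binom t2\delta\le L+t\theta/2$, a contradiction.
\end{proof}

\section{Local Systems with Lists}\label{sec:lists}
\begin{notation}
From now on $n=2^\ell$ is sufficiently large, and
\[
Q=n^{42},\qquad K=124\log Q,\qquad \delta=Q^{-30}.
\]
The field $\F$ has $2^K$ elements, identified with the strings in $\{0,1\}^K$. Implied constants are absolute, so $|\F|=n^{O(1)}$. Polynomials are multilinear over $\F$ unless stated otherwise.
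\end{notation}

\begin{definition}
Consider a set of \emph{positions}, each with a finite alphabet. A \emph{list assignment} $\cL$ gives each position $\pi$ a subset $\cL(\pi)$ of its alphabet. It is \emph{bounded} if $|\cL(\pi)|\le Q$ for all $\pi$, and it is a \emph{table} if $|\cL(\pi)|=1$ for all $\pi$.
\end{definition}

\begin{definition}
A \emph{local system} has variables ranging over $\F$ and conditions of two kinds: nonempty \emph{relations} on one to three variables, and \emph{lookups} $y\in\cL(\pi)$, where $y$ is a variable and $\pi$ is a position. Its \emph{size} is its number of variables and conditions. Its solutions depend on $\cL$.
\end{definition}

A linear equation with $t$ terms becomes a local system of size $O(t)$ once variables for its partial sums are added. We make this replacement tacitly.

\section{A Recursive Commitment and a List-Sound PCP}\label{sec:first}
Fix $3\le m\le\ell$. A \emph{message} is a map $X:\{0,1\}^m\to\F$. We identify it with its multilinear extension to $\F^m$.

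\paragraph{The tree.}
Each node $\nu$ of a ternary tree carries a set $J\subseteq[m]$, and the root carries $[m]$. A node with $|J|=2$ is a leaf. Otherwise $J$ is split into three \emph{parts} $J_1,J_2,J_3$ whose sizes differ by at most one, and the child $\nu_i$ carries $J\setminus J_i$. Since $2\le|J\setminus J_i|\le\frac45|J|$, the tree has depth $O(\log m)$ and $m^{O(1)}$ nodes. The sizes $|J|$ along a path sum to at most $5m$.

\paragraph{Seeds.}
Let $b=2\lceil\ell/m\rceil$, so that $2\ell\le bm\le4\ell$. The \emph{sample points} of a part with $e$ coordinates are the points
\[
(x,x^2,x^4,\dots,x^{2^{e-1}}),\qquad x\in\{0,1\}^{be},
\]
where $x$ is padded with zeros to an element of $\F$. A \emph{seed} is a tuple $s=(\sigma_1,\sigma_2,\sigma_3,\lambda)$ of four $K$-bit strings. At an inner node, cut $\sigma_i$ into $\lfloor K/(b|J_i|)\rfloor$ blocks of $b|J_i|$ bits, discarding the remainder. Let $H_i(s)$ be the resulting sequence of sample points of $J_i$. Its length is at most $M:=K/b=O(m)$. The \emph{$s$-hash} of a sequence $(y_t)$ over $\F$ is $\sum_ty_t\lambda^t$. Products of sequences are read in lexicographic order.

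An \emph{$i$-slab over $s$} consists of the seed $s$ and, for each term $u$ of $H_i(s)$, a polynomial in the variables $J\setminus J_i$, called the entry at $u$. The $i$-slab \emph{of} a polynomial $g$ in the variables $J$ has as entries the restrictions of $g$ obtained by setting $J_i$ to $u$.

For a sequence of at most $M$ polynomials in the variables $J\setminus J_i$, its \emph{fingerprint} $\fp_\rho$ under a seed $\rho$ is the $\rho$-hash of all their values on $\prod_{i'\ne i}H_{i'}(\rho)$. For a message $X$, let $\tg_s(X)$ be the $s$-hash of its values on $H_1(s)\times H_2(s)\times H_3(s)$, taken at the root.

\paragraph{Cells and positions.}
Put $U_{\rm root}=\{0,1\}^m$. For an inner node $\nu$, each $U_{\nu_i}$ consists of the points obtained from a point of $U_\nu$ by overwriting some, possibly none, of the three parts of $\nu$ with sample points. A \emph{cell} of $\nu$ is a subcube of $\F^m$ that has free coordinates $J$ and meets $U_\nu$. Cells of different nodes are regarded as different. For a cell $B$ of $\nu$, we write $B_{i,u}$ for the subcube of $B$ in which $J_i$ is set to $u$. It is a cell of $\nu_i$ whenever $u$ is a sample point.

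The positions have alphabet $\F$. We list them together with their values in the \emph{table of $X$}.
\begin{itemize}
\item $(B,k)$, for a leaf cell $B$ and $k\in[4]$, holds the $k$-th coefficient of $X|_B$.
\item $(B,i,k,s,\rho)$, for an inner cell $B$, $i\in[3]$, seeds $s,\rho$, and $1\le k\le|H_i(s)|$, holds $\fp_\rho$ of the first $k$ entries of the $i$-slab of $X|_B$ over $s$.
\end{itemize}

\paragraph{Opening.}
Let $\omega=(s_1,s_2,s_3,\rho_1,\dots,\rho_{18})$ be a tuple of seeds and let $\emptyset\ne I\subseteq\{0,1\}^m$. Put $Z_{\rm root}=I$. For an inner node $\nu$, obtain $Z_\nu^+$ from $Z_\nu$ by overwriting, in all possible ways, some or none of the parts $J_i$ with terms of $H_i(s)$. Here $s$ is any seed of $\omega$, and it may differ from part to part. Put $Z_{\nu_i}=Z_\nu^+$ for $i\in[3]$. Thus $Z_\nu\subseteq U_\nu$. A cell of $\nu$ is \emph{active} if it meets $Z_\nu$.

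\begin{definition}
The local system $\Open(\omega,I)$ has a variable $Y(z)$ for each $z\in\bigcup_\nu Z_\nu$, a tag variable, and the following families of conditions.
\begin{itemize}
\item[(a)] Each active cell $B$ of a leaf $\nu$ has four variables, the $k$-th of which lies in $\cL(B,k)$. The polynomial with these coefficients agrees with $Y$ on $Z_\nu\cap B$.
\item[(b)] For each active inner cell $B$ and all $i$, $k$ and $t\in[18]$, take the points of $B$ whose $i$-th part is one of the first $k$ terms of $H_i(s_i)$ and whose other parts run over $\prod_{i'\ne i}H_{i'}(\rho_t)$. The $\rho_t$-hash of the values of $Y$ at these points lies in $\cL(B,i,k,s_i,\rho_t)$.
\item[(c)] The tag variable is the $s_2$-hash of $Y$ on $H_1(s_2)\times H_2(s_2)\times H_3(s_2)$, taken at the root.
\end{itemize}
\end{definition}

Family (a) starts an induction from the leaves. Family (b) confines the slabs of a cell to short lists, where the list of $i$-slabs depends on $s_i$ but on no other seed. Family (c) tells the surviving messages apart.

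\subsection{Correctness of the Recursive Commitment}
\begin{lemma}\label{lem:size}
There are at most $Q$ cells, and $\Open(\omega,I)$ has size $|I|\cdot2^{O(\log^2m)}$. Under the table of $X$, it has a solution with $Y=X$ and tag $\tg_{s_2}(X)$.
\end{lemma}
\begin{proof}
We have $|U_{\nu_i}|\le2^{2b|J|}|U_\nu|$, so every $U_\nu$ has at most $2^{m+10bm}\le n^{41}$ points. There are at most $n$ nodes, which bounds the number of cells. The size bound follows from $|Z_\nu^+|\le(1+21M)^3|Z_\nu|$ and the depth of the tree. The last claim holds by definition.
\end{proof}

\begin{lemma}\label{lem:seed}
For a random seed $s$, each of the following events has probability at most $\delta$:
\begin{itemize}
\item a given nonzero polynomial in the variables of some of the parts of a node vanishes on the product of the corresponding $H_i(s)$;
\item two given distinct sequences of equal length have the same fingerprint;
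\item two given distinct messages have the same tag.
\end{itemize}
\end{lemma}
\begin{proof}
On the sample points of a part of size $e$, a nonzero polynomial becomes a nonzero univariate polynomial in $x$ of degree less than $2^e$. It vanishes at one random sample point with probability at most $2^{e-be}\le2^{-be/2}$. The blocks use at least $K/2$ bits, so it vanishes on all of $H_i(s)$ with probability at most $2^{-K/4}=Q^{-31}$. Treating the parts one after another gives $3Q^{-31}$ for a product. Hashing adds at most $M^32^{-K}\le Q^{-31}$.
\end{proof}

The next lemma is one level of the recursion. Given $s_1,s_2,s_3$, an $i$-slab over $s_i$ determines, by evaluation, an array indexed by the terms of $H_1(s_1)\times H_2(s_2)\times H_3(s_3)$.

\begin{lemma}\label{lem:slabs}
Fix an inner node. For each $i$ and $s$, let $\cA_i(s)$ be a set of at most $Q^3$ $i$-slabs over $s$. There is a set $\Lambda$ of at most $Q^{11}$ polynomials in the variables $J$ such that the following holds with probability at least $1-Q^{-3}$ over independent $s_1,s_2,s_3$. Whenever three slabs $A_i\in\cA_i(s_i)$ determine the same array, $A_2$ is the slab of a member of $\Lambda$.
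\end{lemma}
\begin{proof}
Put $L=Q^3$, $\theta=Q^{-7}$ and $\eta=Q^{-9}$. Let $\Lambda$ consist of the polynomials whose 2-slab over $s$ lies in $\cA_2(s)$ with probability at least $\theta/2$. Two distinct polynomials have the same 2-slab with probability at most $\delta$. Indeed, their difference, expanded in the variables outside $J_2$, has a nonzero coefficient, and Lemma~\ref{lem:seed} applies to it. Hence $|\Lambda|\le4L/\theta\le Q^{11}$ by Lemma~\ref{lem:count}.

Measure a set $\mathcal S$ of $i$-slabs by $\mu_i(\mathcal S)=\mathbb E_s|\mathcal S\cap\cA_i(s)|$. The total measure is at most $L$, and $\mathcal S$ meets $\cA_i(s)$ with probability between $\mu_i(\mathcal S)/L$ and $\mu_i(\mathcal S)$.

Call two slabs of different directions \emph{compatible} if every entry of one and every entry of the other restrict to the same polynomial on the intersection of their subcubes. By Lemma~\ref{lem:seed}, two incompatible slabs determine the same array with probability at most $\delta$ over the remaining seed.

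For a 3-slab $C$ and $i\in\{1,2\}$, let $N_i(C)$ be the set of $i$-slabs compatible with $C$. Let $\beta(C)$ be the $(\mu_1\times\mu_2)$-measure of the incompatible pairs in $N_1(C)\times N_2(C)$. The members of such a pair determine the same array when the third seed is that of $C$. Therefore
\begin{equation}\label{eq:beta}
\int\beta\,d\mu_3\le L^3\delta .
\end{equation}
Call $C$ \emph{good} if $\mu_i(N_i(C))\ge\theta$ for $i=1,2$ and $\beta(C)\le\eta\theta/2$.

\medskip\noindent\textbf{Claim.} \emph{If $C$ is good, then all of $N_2(C)$, except for a set of measure at most $Q^{-8}$, consists of slabs of one member of $\Lambda$.}

\smallskip
Call $A\in N_1(C)$ typical if the members of $N_2(C)$ incompatible with it have measure at most $\eta$. By Markov's inequality the typical slabs have measure at least $\theta/2$, so their seeds have probability at least $\theta/(2L)>\delta$. By Lemma~\ref{lem:seed}, no nonzero polynomial in the variables $J_1$ vanishes on $H_1(s)$ for all these seeds. We can thus choose, among their sample points, a set $W$ of $2^{|J_1|}\le Q$ points on which such polynomials have unique interpolation.

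For each $u\in W$ choose a typical slab $A^u$ and an entry of it at $u$. Interpolation gives a polynomial $g$ in the variables $J$ that restricts to the chosen entry at each $u\in W$. Suppose a 2-slab is compatible with all the $A^u$. Each of its entries then agrees with $g$ whenever the first part lies in $W$, and hence everywhere. So it is a slab of $g$. The other members of $N_2(C)$ have measure at most $Q\eta=Q^{-8}\le\theta/2$. It follows that the 2-slabs of $g$ have measure at least $\theta/2$, that is, $g\in\Lambda$. This proves the claim.

\medskip
If $A_1,A_2,C$ violate the conclusion of the lemma, one of four events occurs.
\begin{itemize}
\item $C$ is incompatible with $A_1$ or $A_2$, although the arrays agree. This has probability at most $2L^2\delta$.
\item For some $i$, we have $A_i\in N_i(C)$ and $\mu_i(N_i(C))<\theta$. This has probability at most $2L\theta$.
\item $\beta(C)>\eta\theta/2$. By~\eqref{eq:beta} this has probability at most $2L^3\delta/(\eta\theta)$.
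\item $C$ is good and $A_2$ lies in its exceptional set. This has probability at most $LQ^{-8}$.
\end{itemize}
The sum is $2Q^{-24}+2Q^{-4}+2Q^{-5}+Q^{-5}\le Q^{-3}$.
\end{proof}

\begin{lemma}\label{lem:commit}
For every bounded $\cL$ there is a set $\Lambda$ of at most $Q^{11}$ messages such that, for all but a $1/Q$ fraction of the $\omega$:
\begin{itemize}
\item[(i)] the members of $\Lambda$ have distinct values of $\tg_{s_2}$;
\item[(ii)] for every $I$ and every solution of $\Open(\omega,I)$, some $X\in\Lambda$ agrees with $Y$ on $I$ and has $\tg_{s_2}(X)$ equal to the tag variable.
\end{itemize}
\end{lemma}
\begin{proof}
We first give every cell $B$ a set $\Lambda(B)$ of at most $Q^{11}$ polynomials, depending only on $\cL$. For a leaf cell, take those whose $k$-th coefficient lies in $\cL(B,k)$ for each $k\in[4]$.

For an inner cell, call a sequence of $k$ polynomials in the variables $J\setminus J_i$ \emph{popular} for $(B,i,s)$ if its fingerprint lies in $\cL(B,i,k,s,\rho)$ for at least a $1/Q$ fraction of the $\rho$. The empty sequence is also popular. By Lemmas~\ref{lem:count} and~\ref{lem:seed}, at most $2Q^2\le Q^3$ sequences of each length are popular. Let $\cA_i(s)$ be the set of $i$-slabs over $s$ whose full sequence of entries is popular, and obtain $\Lambda(B)$ from Lemma~\ref{lem:slabs}. Let $\Lambda$ be the set belonging to the root cell.

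Next we exclude four events. The union bounds range over all cells, active or not. For this reason it does not matter that the active cells depend on $\omega$.
\begin{itemize}
\item[(E1)] For some $B,i,k$, a popular sequence of length $k-1$ for $(B,i,s_i)$, followed by a member of $\Lambda(B_{i,u})$ with $u$ the $k$-th term of $H_i(s_i)$, is not popular, yet has its fingerprint in $\cL(B,i,k,s_i,\rho_t)$ for all $t\in[18]$. There are at most $Q^2$ triples $(B,i,k)$. Given one of them and $s_i$, there are at most $Q^{14}$ candidates. The probability is thus at most $Q^{2+14-18}=Q^{-2}$.
\item[(E2)] The conclusion of Lemma~\ref{lem:slabs} fails for some cell. The probability is at most $Q^{-2}$.
\item[(E3)] For some cells $B$ and $B'=B_{1,u}$, there are $g\in\Lambda(B)$ and $g'\in\Lambda(B')$ such that $g|_{B'}$ and $g'$ are distinct but agree on $H_2(s_2)\times H_3(s_2)$. Since $B'$ determines $B$, the probability is at most $Q^{23}\delta$.
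\item[(E4)] Two members of $\Lambda$ have the same tag. The probability is at most $Q^{22}\delta$.
\end{itemize}
The total is less than $1/Q$. Suppose none of these events occurs, so that (i) holds, and fix a solution of $\Open(\omega,I)$. We show, from the leaves up, that for each active cell $B$ of a node $\nu$ some member of $\Lambda(B)$ agrees with $Y$ on $Z_\nu\cap B$. For leaves this is family (a).

Let $B$ be an active inner cell. For each term $u$ of $H_i(s_i)$ the cell $B_{i,u}$ is active. By induction, a member of $\Lambda(B_{i,u})$ agrees with $Y$ on $Z_\nu^+\cap B_{i,u}$. These polynomials form an $i$-slab $A_i$ over $s_i$. The hashes in family (b) are exactly the fingerprints of its prefixes. As (E1) does not occur, induction on $k$ shows that every prefix is popular, so $A_i\in\cA_i(s_i)$. All three slabs determine the array given by $Y$. As (E2) does not occur, $A_2$ is the slab of some $g\in\Lambda(B)$. Consequently
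\begin{equation}\label{eq:agree}
Y=g\quad\text{at all points of $Z_\nu^+\cap B$ whose second part lies in $H_2(s_2)$.}
\end{equation}

Now let $z\in Z_\nu\cap B$ have first part $u$. Then $B'=B_{1,u}$ is an active cell, so some $g'\in\Lambda(B')$ agrees with $Y$ on $Z_\nu^+\cap B'$. This set contains $z$, as well as the points of $B'$ whose other two parts lie in $H_2(s_2)\times H_3(s_2)$. By~\eqref{eq:agree}, $g$ and $g'$ agree on the latter points. As (E3) does not occur, $g'=g|_{B'}$. Hence $Y(z)=g(z)$, completing the induction.

At the root we get $X=g\in\Lambda$ agreeing with $Y$ on $I$. The statement about the tag follows from~\eqref{eq:agree} and family (c).
\end{proof}

\subsection{The PCP Result}
Apply Theorem~\ref{thm:base} to $\varphi$ with error $Q^{-12}$, and identify the $n$ variables with $\{0,1\}^\ell$. Let $I_\xi$ be the set of variables of $\Gamma_\xi$. Define $S_1(\xi,\omega)$ as the system $\Open(\omega,I_\xi)$ for $m=\ell$, with one more relation for each clause of $\Gamma_\xi$. That relation says that the values of $Y$ at the variables of the clause are Boolean and satisfy it.

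\begin{theorem}\label{thm:pcp}
The systems $S_1(\xi,\omega)$ are indexed by $O(\log n)$ bits and have size at most $w_1=2^{O((\log\log n)^2)}$. If $\varphi$ is satisfiable, there is a table under which all of them have solutions. If not, then under any lists of size at most $Q=n^{42}$, at most a $2/Q$ fraction of them have solutions.
\end{theorem}
\begin{proof}
The first two claims follow from Lemma~\ref{lem:size}. For the third, take $\Lambda$ from Lemma~\ref{lem:commit} and turn its members into assignments by replacing non-Boolean values with $0$. Unless $\omega$ is exceptional, a solution implies that one of these $Q^{11}$ assignments satisfies $\Gamma_\xi$. This happens for at most a $1/Q$ fraction of the $\xi$.
\end{proof}

In PCP terms, the verifier reads the positions looked up in $S_1(\xi,\omega)$ and accepts if the answers extend to a solution. It decides this in polynomial time by trying all Boolean values on $I_\xi$ and solving linear equations.

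\section{A Commitment with Constantly Many Lookups}\label{sec:second}
The second commitment handles only very short messages, but it opens a symbol with $211$ lookups. Let $h$ be the largest integer with $T:=105^h\le\sqrt K$, and let $G=\Z_{105}^h$. Take $p_1,\dots,p_w\in G$ from Theorem~\ref{thm:mv}; they can be found by trying all subsets of $G$. Since $h=\Theta(\log\ell)$,
\begin{equation}\label{eq:capacity}
\log w=\Omega\big((\log\log\ell)^3/(\log\log\log\ell)^2\big).
\end{equation}

Let $\F_0=\F_{2^{12}}$ and let $\zeta\in\F_0$ have order $105$. Let $d$ be the least even integer with $d\ge c_2\sqrt K$, where the constant $c_2\ge1$ is fixed in Lemma~\ref{lem:bind}. Identify $\F_0^d$ with the extension of $\F_0$ of degree $d$. On it, the maps $y\mapsto\sum_{i<d/2}a_iy^{|\F_0|^i}$ are $\F_0$-linear. There are $2^{6d^2}\ge2^K$ of them, and counting roots shows that any two differ by a map of rank at least $d/2$ over $\F_0$. This is a Gabidulin code~\cite{G85}. Assign distinct such maps $R(x)$ to the elements $x\in\F$.

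Let $V$ be the space of functions $G\to\F_0^d$. From here on, linearity and rank are over $\F_2$. The dimension of $V$ is $12dT=O(K)$, so $|V|=n^{O(1)}$. Define linear maps on $V$ by
\[
(D(x)v)(t)=R(x)v(t),\qquad (P_jv)(t)=v(t-p_j),\qquad (\chi_jv)(t)=\zeta^{\langle p_j,t\rangle}v(t).
\]
The maps $P_j$ and $\chi_j$ are invertible, and for $x\ne x'$ we have
\begin{equation}\label{eq:rank}
\operatorname{rank}(D(x)-D(x'))\ge6dT\ge6c_2K/105 .
\end{equation}

The positions are the vectors $v\in V$, with alphabet $V$. The \emph{table of} $X\in\F^w$ holds $\psi_X(v)$ at $v$, where $\psi_X=\sum_i\chi_iD(X_i)$.

\begin{definition}\label{def:open}
Given $(u,v)\in V^2$, a tag $a\in V$ \emph{opens $j\in[w]$ as $x\in\F$} if there are vectors $y_c\in V$, $c\in\Z_{105}$, such that
\begin{itemize}
\item[(a)] $\sum_cP_j^{-c}y_c=\chi_jD(x)v$;
\item[(b)] $a\in\cL(u)$, and for all $c$ we have $y_c\in\cL(P_j^cv)$ and $a+y_c\in\cL(u+P_j^cv)$.
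\end{itemize}
\end{definition}

\subsection{Correctness of the Second Commitment}
\begin{lemma}\label{lem:honest}
Under the table of $X$, the tag $\psi_X(u)$ opens every $j$ as $X_j$.
\end{lemma}
\begin{proof}
Take $y_c=\psi_X(P_j^cv)$. Then (b) holds by linearity. For (a), note that
\[
\sum_cP_j^{-c}\psi_XP_j^c=\sum_i\Big(\sum_c\zeta^{c\langle p_i,p_j\rangle}\Big)\chi_iD(X_i).
\]
The inner sum is $0$ for $i\ne j$. For $i=j$ it is $105$, which equals $1$ in $\F_0$.
\end{proof}

The next lemma is a list version of the known link between Freiman's theorem and linearity testing (see Samorodnitsky~\cite{S07}).

\begin{lemma}\label{lem:affine}
There is a constant $c_1$, independent of $V$, such that every bounded $\cL$ admits a set $\cF$ of at most $Q^{c_1}$ affine maps $V\to V$ with the following property. For all but a $3Q^{-3}$ fraction of the pairs $(u,v)$, whenever $a\in\cL(u)$, $y\in\cL(v)$ and $a+y\in\cL(u+v)$, there are $\alpha,\beta,\gamma\in\cF$ with $a=\alpha(u)$, $y=\beta(v)$ and $a+y=\gamma(u+v)$.
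\end{lemma}
\begin{proof}
Let $A=\{(v,y):y\in\cL(v)\}$, so that $|A|\le Q|V|$, and start with $A'=A$. Suppose at least $Q^{-3}|V|^2$ triples in $A'\times A\times A$ sum to zero. By Cauchy--Schwarz, the equation $a_1'+a_1=a_2'+a_2$ has at least $Q^{-7}|V|^3$ solutions with $a_i'\in A'$ and $a_i\in A$. By Cauchy--Schwarz again, it has at most $(E(A')E(A))^{1/2}$ solutions. Since $E(A)\le Q^3|V|^3$, we get $E(A')\ge Q^{-17}|V|^3$. In particular $|A'|\ge Q^{-6}|V|$ and $E(A')\ge Q^{-20}|A'|^3$.

Theorem~\ref{thm:pfr} gives a coset of size at most $Q|V|$ containing $Q^{-O(1)}|V|$ points of $A'$. As $\cL$ is bounded, the projection of this coset to the first coordinate has size at least $Q^{-O(1)}|V|$. Its fibres therefore have size $Q^{O(1)}$, and it is covered by that many graphs of affine maps. One of these graphs contains $Q^{-O(1)}|V|$ points of $A'$. Add its map to $\cF$, delete these points from $A'$, and repeat.

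The process stops after $Q^{O(1)}$ steps. By symmetry, fewer than $3Q^{-3}|V|^2$ triples in $A^3$ with sum zero then have a member in $A'$. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:bind}
Let $c_2$ be a large enough constant and let $\cL$ be bounded. For all but a $1/Q$ fraction of the pairs $(u,v)$, no tag opens an index as two different values.
\end{lemma}
\begin{proof}
Take $\cF$ from Lemma~\ref{lem:affine}. Consider the following affine equations in $(u,v)$, for all $j,c,x$ and all choices of maps from $\cF$:
\begin{align}
\alpha(u)+\beta(P_j^cv)&=\gamma(u+P_j^cv),\label{eq:one}\\
\textstyle\sum_cP_j^{-c}\beta_c(P_j^cv)&=\chi_jD(x)v.\label{eq:two}
\end{align}
As $w\le\sqrt K$, there are at most $2^{(105c_1+2)K}$ of them. Put $\tau=(105c_1+3)K$. An equation whose linear part has rank above $\tau$ holds with probability at most $2^{-\tau}$. So, except with probability $2^{-K}+315wQ^{-3}\le1/Q$, every equation that holds has rank at most $\tau$, and the conclusion of Lemma~\ref{lem:affine} holds for all the pairs $(u,P_j^cv)$.

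Assume this, and let $a$ open $j$ as $x$. Fix $\alpha\in\cF$ with $\alpha(u)=a$, making the choice independently of $x$. For each $c$ there are $\beta_c,\gamma_c\in\cF$ satisfying~\eqref{eq:one} with $y_c=\beta_c(P_j^cv)$. Denote linear parts by bars. Setting one of the two arguments to zero in the linear part of~\eqref{eq:one} shows that $\bar\alpha-\bar\gamma_c$ and $\bar\beta_c-\bar\gamma_c$ have rank at most $\tau$. So $\bar\alpha-\bar\beta_c$ has rank at most $2\tau$. Equation~\eqref{eq:two} holds as well, and therefore
\[
\operatorname{rank}\Big(\sum_cP_j^{-c}\bar\alpha P_j^c-\chi_jD(x)\Big)\le211\tau .
\]
If $a$ also opens $j$ as $x'$, then $D(x)-D(x')$ has rank at most $422\tau$. For $6c_2/105>422(105c_1+3)$, inequality~\eqref{eq:rank} forces $x=x'$.
\end{proof}

\section{Reduction to Depth Seven and a Polynomial Hardness Result}\label{sec:formula}
We use three layers of commitments. Let $\Omega=(\xi,\omega_1,\omega_2,u,v)$ collect all their random choices. It has $O(\log n)$ bits.

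\begin{itemize}
\item[(1)] The first layer is the system $S_1=S_1(\xi,\omega_1)$ of Theorem~\ref{thm:pcp}.

\item[(2)] The second layer commits to a solution of $S_1$. Name the variables of $S_1$ by distinct points of $\{0,1\}^m$, where $m=\lceil\log w_1\rceil=O(\log^2\ell)$. For each pair $(\xi,\omega_1)$ take a new copy of the positions of Section~\ref{sec:first} with this $m$. For a condition $C$ of $S_1$ on the variable set $I_C$ and for $a_1\in\F$, let $S_2(C,a_1)$ consist of $\Open(\omega_2,I_C)$, the condition $C$ imposed on $Y|_{I_C}$, and the relation that the tag variable equals $a_1$. Its size is at most $w_2=2^{O((\log\log\ell)^2)}$. Its variables and lookups do not depend on $a_1$.

\item[(3)] The third layer commits to a solution of $S_2(C,a_1)$. By~\eqref{eq:capacity} we have $w_2\le w$, so the variables of this system can be named by indices in $[w]$. For each $(\xi,\omega_1,\omega_2,C)$ take a new copy of the positions of Section~\ref{sec:second}.
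\end{itemize}

Let $C'$ be a condition of $S_2(C,a_1)$ and let $a_2\in V$. A \emph{witness} for $C'$ gives each variable $j$ of $C'$ a value $x_j$ and vectors $(y_c)$ satisfying Definition~\ref{def:open}(a) for $j$ and $x_j$. If $C'$ is a relation, the values must satisfy it. The \emph{requests} of the witness are the pairs (position, value) that Definition~\ref{def:open}(b) requires for the tag $a_2$. If $C'$ is a lookup of $j$ at $\pi$, then $(\pi,x_j)$ is a further request.

Let $\Pi(\Omega)$ be the set of positions requested under $\Omega$, over all $a_1,C,a_2,C'$ and all witnesses. The tags and witnesses affect only the requested values, so $|\Pi(\Omega)|\le212w_1w_2\le n$.

Following~\cite{DS04}, the Boolean variables stand for pairs of a position and a value. We weight them by making copies. There is a variable $z(\pi,y,\Omega)$ for each $\Omega$, each $\pi\in\Pi(\Omega)$ and each $y$ in the alphabet of $\pi$. Write $[\pi,y]$ for the conjunction of $z(\pi,y,\Omega)$ over all $\Omega$ with $\pi\in\Pi(\Omega)$.

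\begin{definition}
Let $k^*=\sum_\Omega|\Pi(\Omega)|$ and $\Phi=\bigwedge_\Omega\Phi_\Omega$, where
\[
\Phi_\Omega=\bigvee_{a_1\in\F}\ \bigwedge_{C\in S_1}\ \bigvee_{a_2\in V}\ \bigwedge_{C'\in S_2(C,a_1)}\ \bigvee_{\text{witnesses for }C'}\ \bigwedge_{\text{requests }(\pi,y)}[\pi,y].
\]
\end{definition}

\subsection{Correctness of the Reduction}
\begin{lemma}\label{lem:poly}
The formula $\Phi$ has depth seven and can be constructed in time $n^{O(1)}$.
\end{lemma}
\begin{proof}
The conjunctions $[\pi,y]$ merge into the lowest level. A condition has at most $(|\F||V|^{105})^3=n^{O(1)}$ witnesses. All other index sets also have polynomial size and can be enumerated in polynomial time.
\end{proof}

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then $\opt(\Phi)\le k^*$.
\end{lemma}
\begin{proof}
Fill the first layer with the table from Theorem~\ref{thm:pcp}. For each $(\xi,\omega_1)$ fix a solution $X$ of $S_1$, padded with zeros, and fill the second layer with its table. For each $\omega_2$ put $a_1=\tg_{s_2}(X)$, where $s_2$ is the second seed of $\omega_2$. By Lemma~\ref{lem:size}, each $S_2(C,a_1)$ has a solution $X'$. Pad it, fill the third layer with its table, and put $a_2=\psi_{X'}(u)$. By Lemma~\ref{lem:honest}, every $C'$ has a witness whose requests agree with the tables. Make $z(\pi,y,\Omega)$ true exactly when $y$ is the table value at $\pi$. This satisfies $\Phi$ with $k^*$ true variables.
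\end{proof}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable, then $\opt(\Phi)>nk^*$.
\end{lemma}
\begin{proof}
Suppose an assignment of weight at most $nk^*$ satisfies $\Phi$. Let $\cL(\pi)$ be the set of $y$ for which $[\pi,y]$ is true, and give unused positions empty lists. Then
\[
\sum_\Omega\sum_{\pi\in\Pi(\Omega)}|\cL(\pi)|\le nk^*,
\]
so the inner sum has average at most $n^2$. Empty every list with more than $Q$ elements. Now $\cL$ is bounded, and the lists on $\Pi(\Omega)$ have changed for at most an $n^2/Q$ fraction of the $\Omega$.

Each copy of the second layer is determined before $\omega_2$ is chosen, and each copy of the third before $(u,v)$ is chosen. Hence, with probability at least $1-(n^2+1+w_1+2)/Q>0$, all of the following hold:
\begin{itemize}
\item the lists on $\Pi(\Omega)$ are unchanged;
\item $\omega_2$ satisfies Lemma~\ref{lem:commit} for the copy belonging to $(\xi,\omega_1)$, with message set $\Lambda$;
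\item $(u,v)$ satisfies Lemma~\ref{lem:bind} for the copy belonging to each $C$;
\item $S_1$ has no solution (Theorem~\ref{thm:pcp}).
\end{itemize}

Fix such an $\Omega$ and a tag $a_1$ that makes $\Phi_\Omega$ true. For each $C$ there is a tag $a_2$ such that every condition of $S_2(C,a_1)$ has a witness with all its requests in $\cL$. That tag opens each variable as at most one value. The witnesses therefore agree on shared variables, and together they give a solution of $S_2(C,a_1)$.

By Lemma~\ref{lem:commit}(ii), some $X^C\in\Lambda$ has tag $a_1$ and satisfies $C$. By Lemma~\ref{lem:commit}(i), the message $X^C$ is the same for all $C$. It is then a solution of $S_1$, a contradiction.
\end{proof}

\subsection{The Bounded Depth Hardness Result}
\begin{theorem}\label{thm:main}
There is a constant $\varepsilon>0$ such that it is NP-hard, under deterministic polynomial time reductions, to approximate $\MMSA_7$ on formulae of size $N$ to within a factor of $N^\varepsilon$. The same holds for $\MMSA_t$ for every $t\ge7$.
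\end{theorem}
\begin{proof}
Lemmas~\ref{lem:yes} and~\ref{lem:no} give a gap of $n$, and $N\le n^{O(1)}$ by Lemma~\ref{lem:poly}. Larger depths are reached by adding gates of fan-in one.
\end{proof}

\begin{remark}
Read $\wedge$ as series composition, $\vee$ as parallel composition, and each leaf as an edge labelled by its variable. Then $\opt(\Phi)$ is the least number of distinct labels on a path between the terminals. With the two compositions exchanged, it is the least number of labels on a cut between them. So both problems are NP-hard to approximate to within a polynomial factor on series-parallel multigraphs.
\end{remark}

\section{Pure Horn CNFs: Numbers of Clauses and Literals}\label{sec:horn}
A pure Horn CNF is a conjunction of implications $S\to x$, where $S$ is a set of variables. A \emph{round} of forward chaining adds to the current set the head $x$ of every implication whose body $S$ it contains. The closure reached in this way depends only on the function represented~\cite{HK93}. Let $\mathrm{cl}(f)$ and $\mathrm{lit}(f)$ be the least numbers of clauses and of literals in a pure Horn CNF for $f$. The following theorem yields in particular the polynomial factor conjectured in~\cite{BG}. Its reduction uses the amplification devices of~\cite{BDMT10,BG}.

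\begin{theorem}
For every $\gamma\in(0,1]$ there is $\varepsilon>0$ such that it is NP-hard to approximate $\mathrm{cl}(f)$, and also $\mathrm{lit}(f)$, to within $r^\varepsilon$, where $f$ is given by a pure Horn CNF with $r$ variables and $O(r^{1+\gamma})$ clauses. This holds under either one of the following restrictions:
\begin{itemize}
\item[(a)] forward chaining from any set stops after at most fifteen rounds;
\item[(b)] every clause has at most three literals.
\end{itemize}
\end{theorem}
\begin{proof}
Let $x_1,\dots,x_q$ be the variables of the formula $\Phi$ of Section~\ref{sec:formula}. Take $q+1$ copies of its gates over these common inputs. For each $i$, add a private conjunction of the $q+1$ outputs, and identify its top gate with $x_i$. In case (a) this conjunction is one gate. In case (b) all gates are expanded into binary trees. The \emph{core} $\Theta$ has a variable for each gate. The inputs of an $\wedge$ gate jointly imply it, and each input of an $\vee$ gate implies it.

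A \emph{key} is a set whose closure under $\Theta$ contains all core variables. We claim that the least size of a key is $\opt(\Phi)$. A set of inputs satisfying $\Phi$ derives all outputs, then all inputs, and then all gates. Conversely, let $S$ be a key with $|S|\le q$. Some copy, with output $o$, has no gate in $S$. Let $A$ be the set of $x_i$ whose private conjunction, including $x_i$ itself, meets $S$. Then $|A|\le|S|$. Consider the set consisting of
\begin{itemize}
\item all gates of the other copies,
\item the gates of this copy that are true on $A$,
\item the private conjunctions of the members of $A$, and
\item all other private gates that do not have $o$ below them in their tree.
\end{itemize}
If $A$ did not satisfy $\Phi$, this set would be closed, contain $S$ and omit $o$. So $A$ satisfies $\Phi$, which proves the claim.

Let $\Theta$ have $L$ literals and put $t=\lceil L^{1/\gamma}\rceil$. Define $f$ by $\Theta$ together with the clauses $v_j\to x_i$, for new variables $v_1,\dots,v_t$ and all $i\in[q]$. Then $t\le r\le2t$, and there are $O(r^{1+\gamma})$ clauses. Keeping only those $v_j\to x_i$ with $x_i$ in a fixed minimum satisfying set preserves $f$. Hence $\mathrm{lit}(f)\le L+2t\,\opt(\Phi)$.

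In any representation of $f$, forward chaining from $v_j$ reaches the whole core and no other new variable. The clauses it uses that do not contain $v_j$ are consequences of $\Theta$, as is seen by making all new variables false. So the heads of the used clauses that do contain $v_j$ form a key. These sets of clauses are disjoint for different $j$. Altogether,
\[
t\,\opt(\Phi)\le\mathrm{cl}(f)\le\mathrm{lit}(f)\le3t\,\opt(\Phi).
\]
The gap is thus at least $n/3$, while $r\le n^{O(1/\gamma)}$.

Finally, in case (a) the gates stabilize within seven rounds as long as the inputs do not change. The inputs change at most once, when all of them are derived together, and this happens by round eight. Fifteen rounds therefore suffice.
\end{proof}

\section{Conclusion}\label{sec:end}
From depth seven on, the approximability of $\MMSA_t$ is polynomial: unless $\mathrm P=\mathrm{NP}$, the best ratio lies between $N^\varepsilon$ and the bound $\tilde O(N^{1-\delta_t})$ of~\cite{CMV23}. Our exponent $\varepsilon$ is very small, and we have made no attempt to optimize it. It would be interesting to know whether the hardness exponent tends to $1$ with the depth.

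Depths three to six, and with them \textsc{Label-Cover} itself, are not covered, and we do not prove the Sliding Scale Conjecture. The obstacle is the use of the two tags. Each must stay fixed while an unbounded number of conditions is checked, and this costs two levels of the formula per tag. By Theorem~\ref{thm:main}, a reduction from $\MMSA_7$ to $\MMSA_3$ that preserves polynomial gaps would settle the remaining depths.

\end{document}
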